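\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\Cdim}{\operatorname{Confdim}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\begin{document}

\title[Convex cocompact Gromov--Thurston groups]{Infinitely many quasiisometry types of convex cocompact Gromov--Thurston groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Douba constructed convex cocompact right-angled reflection groups in dimension $5$ that have $3$-sphere limit sets but are not virtually $4$-dimensional hyperbolic lattices. We show that such groups fall into infinitely many quasiisometry classes, and that the Hausdorff dimension of the limit set can be arbitrarily close to $3$. Without the reflections, the same holds in every higher dimension. The main step is a strict lower bound for conformal dimension.
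\end{abstract}

\maketitle

Let $G<\Isom(\HH^{d+1})$ be {\em convex cocompact}, that is, discrete and cocompact on some nonempty closed convex subset of $\HH^{d+1}$. The limit set $\Lambda\subset\partial_\infty\HH^{d+1}$ is then a quasisymmetric copy of the Gromov boundary of $G$. A compact metric space is {\em $p$-regular} if it carries a measure giving mass comparable to $r^p$ to each ball of radius $r\leq 1$. The (Ahlfors regular) {\em conformal dimension} $\Cdim\Lambda$ is the infimum of the $p$ for which $\Lambda$ is quasisymmetric to a $p$-regular space. It depends only on the quasiisometry class of $G$~\cite{Pansu,MT}, and it is at least the topological dimension of $\Lambda$. By Sullivan~\cite{Sullivan}, the set $\Lambda$ is itself regular, with Hausdorff dimension $\dim_H\Lambda$ equal to the critical exponent of $G$, so that $\Cdim\Lambda\leq\dim_H\Lambda$. If $G$ is virtually isomorphic to a cocompact lattice in $\Isom(\HH^d)$, then $\Lambda$ is a $(d-1)$-sphere of conformal dimension $d-1$. We prove the following.

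\begin{theorem}\label{main}
There is a sequence of pairwise non-quasiisometric convex cocompact right-angled reflection groups $G_j<\Isom(\HH^5)$ whose limit sets $\Lambda_j$ are homeomorphic to $S^3$ and satisfy
\[
3<\Cdim\Lambda_j\leq\dim_H\Lambda_j\longrightarrow 3 .
\]
\end{theorem}

Here a {\em reflection group} is a discrete group generated by reflections in hyperplanes. It is {\em right angled} if all dihedral angles of its fundamental polyhedron equal $\pi/2$. No finite-index subgroup of $G_j$ embeds discretely in $\Isom(\HH^4)$, since for cohomological reasons its image would be a cocompact lattice. Thus Theorem~\ref{main} contains the main theorem of Douba~\cite{Douba}, which provides right-angled groups with this last property. It also confirms the expectation, expressed in~\cite{Douba}, that the Hausdorff dimension can be brought arbitrarily close to $3$. The boundary of a Gromov-hyperbolic right-angled Coxeter group is never a sphere of dimension $\geq4$ (see~\cite{JS,Douba}), but the rest of the statement survives in all higher dimensions.

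\begin{theorem}\label{alldim}
For every $d\geq4$, there is a sequence of pairwise non-quasiisometric convex cocompact groups $G_j<\Isom(\HH^{d+1})$ whose limit sets $\Lambda_j$ are homeomorphic to $S^{d-1}$ and satisfy
\[
d-1<\Cdim\Lambda_j\leq\dim_H\Lambda_j\longrightarrow d-1 .
\]
Moreover, $G_j$ is the fundamental group of a closed Riemannian $d$-manifold with sectional curvatures in $[-1-\frac1j,-1]$.
\end{theorem}

The first reflection groups in $\Isom(\HH^5)$ with $3$-sphere limit sets that are not virtually lattices were found by Lee--Marquis~\cite{LM}; they are not right angled. Convex cocompact examples in all dimensions were anticipated by Gromov--Thurston~\cite[\S3.7]{GT} and announced by Kapovich~\cite{Kapovich} (see the discussion in~\cite{Douba}), and we make no claim to their bare existence. Our groups come from the branched covers of~\cite{GT}, and for $d=4$ they are instances of Douba's construction. What is new is that they can be told apart up to quasiisometry.

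Sisto--Viaggi~\cite{SV} distinguish homotopy types of Gromov--Thurston manifolds, and they point out that the quasiisometry classification is poorly understood. Ma~\cite{Ma}, building on~\cite{CDSS}, recently obtained infinitely many quasiisometry classes of hyperbolic Coxeter groups with boundary $S^3$ by making the conformal dimension tend to infinity. His groups are not right angled, and only finitely many of them can be convex cocompact in $\Isom(\HH^5)$, where the conformal dimension is at most $4$. We work at the opposite end of the scale, where the difficulty is the strict inequality $\Cdim\Lambda>d-1$. The rigidity theorems of Yue~\cite{Yue} and Bonk--Kleiner~\cite{BK} show that, for our groups, no individual metric has dimension $d-1$. They do not prevent the infimum from being $d-1$.

We bound the conformal dimension from below by means of flows, in the tradition of Pansu~\cite{Pansu} and of $\ell^p$-cohomology~\cite{BP}. Seen from infinity, each component of the branch locus is a small defect in Euclidean space. A defect may raise or lower the cost of a uniform flow, depending on its orientation, but it lowers the cost on average (Lemma~\ref{flows}). The orientations do average out when the defects are sparse (Lemma~\ref{tensor}). The first lemma uses the determinant as a null Lagrangian, a familiar device in the theory of composites~\cite{Milton}. The second uses Koiso's estimate~\cite{Koiso} for the linearized Einstein operator, which Fine--Premoselli~\cite{FP} applied to Gromov--Thurston manifolds for another purpose.

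To set up the proofs, fix integers $d\geq4$ and $k\geq2$, a cocompact lattice $\Gamma_*<\Isom(\HH^d)$ and a number $v_0>0$. Put $n=d-1$ and $q=n/(n-1)$, and write $\dd$ for distance. Let $\cD$ be a nonempty family of codimension-$2$ subspaces of $\HH^d$, with union $|\cD|$. We call $\cD$ {\em $L$-sparse} if its members are pairwise at distance $\geq L$, and if it is invariant under a finite-index subgroup $\Gamma<\Gamma_*$ such that $\Gamma\backslash|\cD|$ has $(d-2)$-volume at most $v_0$. We always take $L$ large.

Let $\pi:X\to\HH^d$ be a simply connected branched cover in which every component of $\pi^{-1}|\cD|$ has cone angle $2\pi k$. With the pulled-back length metric, $X$ is a geodesically complete $\mathrm{CAT}(-1)$ space~\cite{Gromov}. By~\cite[\S2]{GT}, this metric can be smoothed near the branch locus, in an $\Isom(X)$-invariant and bilipschitz manner, to a Riemannian metric with curvatures in $[-1-\epsilon,-1]$, where $\epsilon\to0$ as $L\to\infty$. In particular $\partial_\infty X\cong S^n$.

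We fix upper half-space coordinates $(x,y)\in\RR^n\times(0,\infty)$ on $\HH^d$, which we freely change by similarities. A member $D\in\cD$ not passing through $\infty$ is a Euclidean hemisphere, with center $c_D\in\RR^n$ and radius $r_D$, in a vertical hyperplane with unit normal $\nu_D\in\RR^n$. For the other members we set $r_D=\infty$. Observe that
\begin{equation}\label{rise}
\text{if $(x,y)\in D$ and $y\leq t\leq r_D$, then $(x',t)\in D$ for some $x'$ with $|x-x'|\leq t$.}
\end{equation}

We will need three lemmas. For the first, let $\nu\in\RR^n$ be a unit vector and let $Y$ be the $k$-fold cyclic cover of $\RR^n$ branched over the unit sphere of $\nu^\perp$. Vector fields on $Y$ are regarded as $\RR^n$-valued functions. For $R\geq2$, let $Y_R$ be the part of $Y$ over the ball $B_R$ of radius $R$ about $0$. The space $Y$ has $k$ Euclidean ends. We mark one of them, and denote by $\partial_0Y_R$ the corresponding boundary sphere of $Y_R$, with outward normal $\mathbf n$.

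\begin{lemma}\label{flows}
There is $c>0$ such that, for each large $R$, there are $\beta\in\RR$ and vector fields $\Theta_\xi\in L^q(Y_R)$, depending continuously on the unit vector $\xi\in\RR^n$, with
\begin{gather*}
\int_{Y_R}\Theta_\xi\cdot\nabla v=\int_{\partial_0Y_R}v\;\xi\cdot\mathbf n\quad\text{for all Lipschitz $v$},\\
\int_{Y_R}|\Theta_\xi|^q\leq|B_R|-c+\beta\big((\xi\cdot\nu)^2-\tfrac1n\big).
\end{gather*}
\end{lemma}

\begin{proof}
For $v\in W^{1,n}(Y_R)$ set
\[
J_R(\xi,v)=\frac1n\int_{Y_R}|\nabla v|^n-\int_{\partial_0Y_R}v\;\xi\cdot\mathbf n+\frac{|B_R|}q,\qquad g_R(\xi)=\min_vJ_R(\xi,v).
\]
The boundary term is a bounded linear functional of $\nabla v\in L^n$. By Hahn--Banach and uniform convexity, it is represented by a unique $\Theta_\xi\in L^q$ of least norm. This field depends continuously on $\xi$, and $\|\Theta_\xi\|_q^q=|B_R|-q\,g_R(\xi)$.

We claim that there is $c>0$ such that, for all large $R$,
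\begin{equation}\label{isotropic}
\sum_i\lambda_i\,g_R(\xi_i)\geq c\quad\text{whenever}\quad\lambda_i\geq0,\ \ |\xi_i|=1,\ \ n\sum_i\lambda_i\,\xi_i\otimes\xi_i=I.
\end{equation}
Granting this, a supporting hyperplane to the convex hull of the points $(\xi\otimes\xi,g_R(\xi))$ gives a traceless symmetric form $A$ with $g_R(\xi)\geq c+A(\xi,\xi)$. The function $g_R$ is invariant under $\mathrm O(\nu^\perp)$. After averaging over this group, $A(\xi,\xi)$ is a multiple of $(\xi\cdot\nu)^2-\frac1n$, and the lemma follows.

By the divergence theorem, $J_R-J_2$ is an integral over $Y_R-Y_2$. Its integrand is $\frac1n|\nabla v|^n$ on the unmarked ends. On the marked end it is
\[
\tfrac1n|\nabla v|^n-\xi\cdot\nabla v+\tfrac1q\ \asymp\ |\nabla v-\xi|^2+|\nabla v-\xi|^n .
\]
Hence $J_R$ increases with $R$ to a limit $J_\infty$. Also $g_R$ is bounded uniformly in $R$ and $\xi$: for the upper bound, test with a function equal to $\xi\cdot x$ on the marked end and to $0$ on the others.

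By Carath\'eodory's theorem, it suffices to prove \eqref{isotropic} for sums with $n^2+2$ terms. Suppose it fails along a sequence $R\to\infty$, $c\to0$. Take limits of the $\lambda_i$ and $\xi_i$, and local weak limits of the minimizers modulo constants. By lower semicontinuity we obtain $\lambda_i,\xi_i$ as in \eqref{isotropic} and $v_i\in W^{1,n}_{\rm loc}(Y)$ with
\[
J_\infty(\xi_i,v_i)<\infty,\qquad\sum_i\lambda_iJ_\infty(\xi_i,v_i)\leq0 .
\]
In particular $\nabla v_i-\xi_i\in L^2\cap L^n$ on the marked end, and $\nabla v_i\in L^n$ on the others.

On each end, use a cutoff on the annulus $t<|x|<2t$ to interpolate between $v_i$ (or $v_i-\xi_i\cdot x$, on the marked end) and its mean over that annulus. This gives functions $v_i^t$ that agree with $v_i$ on $Y_t$. Outside $Y_{2t}$, the function $v_i^t$ is constant on each unmarked end and equals $\xi_i\cdot x$ plus a constant on the marked end. The Poincar\'e inequality on annuli shows that $J_\infty(\xi_i,v^t_i)\to J_\infty(\xi_i,v_i)$ as $t\to\infty$.

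Define maps $Y\to\RR^n$ by $F=n\sum_i\lambda_iv_i\xi_i$ and $F^t=n\sum_i\lambda_iv^t_i\xi_i$. Far out, $F^t$ is a translation on the marked end and constant on the others. So for $R>2t$, Stokes' theorem gives $\int_{Y_R}\det\nabla F^t=|B_R|$, and therefore
\[
n\sum_i\lambda_iJ_\infty(\xi_i,v_i^t)=\int_Y\Big(\sum_i\lambda_i|\nabla v_i^t|^n-\det\nabla F^t\Big).
\]
The map $\xi\mapsto(\sqrt{n\lambda_i}\,\xi_i\cdot\xi)_i$ is an isometric embedding, so its adjoint has norm $1$. As $\sum_i\lambda_i=1$, it follows that, for the Hilbert--Schmidt norm,
\[
\det\nabla F^t\leq\big(\tfrac1n|\nabla F^t|^2\big)^{n/2}\leq\Big(\sum_i\lambda_i|\nabla v_i^t|^2\Big)^{n/2}\leq\sum_i\lambda_i|\nabla v_i^t|^n .
\]
Letting $t\to\infty$, we find $\det\nabla F=(\frac1n|\nabla F|^2)^{n/2}$ almost everywhere.

By the Gehring--Reshetnyak form of Liouville's theorem~\cite[Ch.~5]{IM}, a $W^{1,n}_{\rm loc}$ solution of this equation on a domain in $\RR^n$, $n\geq3$, is constant or M\"obius. The complement of the branch locus in $Y$ is connected, so $F$ is the pullback of a single such map $f$ of $\RR^n$. The marked end gives $\nabla f-I\in L^2(\RR^n-B_2)$, while any other end gives $\nabla f\in L^n(\RR^n-B_2)$. These are incompatible, which proves \eqref{isotropic}.
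\end{proof}

For a traceless symmetric form $A$ on $\RR^n$ with $|A|\leq1$, let $\widehat A$ be the tensor field $y^{n-2}\sum A_{ij}\,dx_i\,dx_j$ on $\HH^d$. Its hyperbolic norm is $|A|y^n$. Integrals over subsets of $\HH^d$ are taken with respect to hyperbolic volume, and $N_1$ denotes the $1$-neighborhood.

\begin{lemma}\label{tensor}
There are $c_0,C>0$, depending only on $\Gamma_*$ and $v_0$, with the following property. For every $L$-sparse family $\cD$, there are symmetric $2$-tensor fields $S_D$ supported in $N_1(D)$, for $D\in\cD$, and a function $\cE\geq\sum_D|S_D|$, such that for all $A$ as above:
\begin{enumerate}
\item[(a)] if $r_D<\infty$, then $\int\langle S_D,\widehat A\rangle=c_0\,r_D^n\,A(\nu_D,\nu_D)$, and for $t\leq 1$ the integral of $|\langle S_D,\widehat A\rangle|$ over $\{y<tr_D\}$ is at most $Ct^2r_D^n$;
\item[(b)] $\big|\sum_D\int_\Omega\langle S_D,\widehat A\rangle\big|\leq C\int_{N_1(\partial\Omega)}\cE\,y^n$ for every compact $\Omega\subset\HH^d$;
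\item[(c)] $\int_{B(z,2)}\cE\leq C/(1+\dd(z,|\cD|))$ for every $z\in\HH^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
The hyperbolic planes meeting $D$ orthogonally foliate $\HH^d$. Let $\Pi_D$ be the traceless part of the orthogonal projection to their tangent planes. Put $S_D=\chi(\dd(\cdot,D)^2)\,\Pi_D$, for a fixed bump function $\chi\geq0$ concentrated near $0$.

Since $D$ has dimension $n-1$, we have $\int_{D\cap\{y<tr_D\}}y^n\leq Ct^2r_D^n$. This gives absolute convergence and the second assertion of (a). By symmetry and scaling, the first assertion holds for some $c_0\in\RR$. At $(x,y)\in D$, the normal plane is spanned by $\nu_D$ and the radial direction. As $A$ is traceless, the mean of $\langle\Pi_D,\widehat A\rangle$ over a horizontal section of $D$ is
\[
y^n\Big(1-\frac{|x-c_D|^2}{(n-1)r_D^2}\Big)A(\nu_D,\nu_D).
\]
Hence $c_0>0$ if the support of $\chi$ is small enough.

The field $S=\sum_DS_D$ is $\Gamma$-invariant, and its $L^2$ norm on $\Gamma\backslash\HH^d$ is bounded in terms of $v_0$. For a traceless symmetric $2$-tensor $\Psi$ on a compact hyperbolic $d$-orbifold, integration by parts gives Koiso's identity
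\[
\|\nabla\Psi\|^2=\tfrac12\int\sum_{i,j,l}(\nabla_i\Psi_{jl}-\nabla_j\Psi_{il})^2+\|\mathrm{div}\,\Psi\|^2+d\,\|\Psi\|^2 .
\]
So $\nabla^*\nabla-2\geq d-2$ on such tensors, and there is a smooth $\Gamma$-invariant solution of $(\nabla^*\nabla-2)\Psi=S$ with $\|\Psi\|\leq C$. Put $\cE=|S|+|\Psi|$.

Let $\varphi$ be an invariant $\frac1t$-Lipschitz function that vanishes on $N_1(|\cD|)$ and equals $1$ at distance $\geq t+1$ from $|\cD|$. Pairing the equation with $\varphi^2\Psi$ gives
\[
(d-2)\|\varphi\Psi\|^2\leq\|\nabla(\varphi\Psi)\|^2-2\|\varphi\Psi\|^2=\int|\nabla\varphi|^2|\Psi|^2\leq C/t^2 .
\]
Since $\Gamma<\Gamma_*$, balls of radius $2$ project to $\Gamma\backslash\HH^d$ with bounded multiplicity, and (c) follows.

Finally, consider the orthonormal frame $e_0=y\partial_y$, $e_i=y\partial_{x_i}$. It is parallel along $e_0$, and $\nabla_{e_i}e_j=\delta_{ij}e_0$ and $\nabla_{e_i}e_0=-e_i$ for $i,j\geq1$. From this one finds $\nabla^*\nabla(y^{-n}\widehat A)=2y^{-n}\widehat A$. As $y^n$ is harmonic with vertical gradient, $(\nabla^*\nabla-2)\widehat A=0$. Let $\psi$ be the indicator function of $\Omega$, mollified with a radial kernel of radius $\frac12$. Then
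\[
\int\langle S,\psi\widehat A\rangle=\int\langle\Psi,(\nabla^*\nabla-2)(\psi\widehat A)\rangle .
\]
Both $(\nabla^*\nabla-2)(\psi\widehat A)$ and $(\psi-1_\Omega)\widehat A$ are supported in $N_1(\partial\Omega)$ and bounded by $Cy^n$. This proves (b).
\end{proof}

The third lemma concerns shadows in $X$. Write $(a|b)_z$ for the Gromov product, extended to $\partial_\infty X$. Let $\delta$ be a constant such that $(a|b)_z\geq\min\{(a|b')_z,(b'|b)_z\}-\delta$ in every $\mathrm{CAT}(-1)$ space. For $z\in X$ write $\pi(z)=(x(z),y(z))$ and $h(z)=\log y(z)$. The function $h$ is $1$-Lipschitz. A {\em descent} is a lift to $X$ of a downward vertical segment; it is a geodesic. Given a number $m>0$, define the closed set
\[
O_r(z)=\{\zeta\in\partial_\infty X:(a|\zeta)_z\leq r\text{ for some descent of length $m$ from $a$ to $z$}\}.
\]
Say that $b\in X$ {\em overlooks $z$ with error $E$} if $\dd(b,a)\leq h(b)-h(a)+E$ for every descent of length $m$ from a point $a$ to $z$. In that case $0\leq\dd(b,z)-(h(b)-h(z))\leq E$.

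\begin{lemma}\label{shadows}
Let $m>E+r+2\delta$, and let $b$ overlook $z$ and $z'$ with error $E$.
\begin{enumerate}
\item[(i)] If $\zeta\in O_r(z)$, then $(b|\zeta)_z\leq r+\delta$.
\item[(ii)] If $y(z')\leq y(z)$ and $O_r(z)$ meets $O_r(z')$, then $\dd(z,z')\leq h(z)-h(z')+M$ and $|x(z)-x(z')|\leq My(z)$, where $M\geq1$ depends only on $E$ and $r$.
\item[(iii)] If $h(b)-h(z)\geq m$, then $O_r(z)\subset O_{E+\delta}(b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $a$ witnesses $\zeta\in O_r(z)$, then $(a|b)_z\geq m-E/2>r+\delta$, and (i) follows from hyperbolicity. Equivalently, $(z|\zeta)_b\geq\dd(b,z)-r-\delta$.

In (ii) we therefore have $(z|z')_b\geq\min\{\dd(b,z),\dd(b,z')\}-r-2\delta$. Hence $\dd(z,z')\leq h(z)-h(z')+E+2r+4\delta$. The second bound follows, since $\cosh\dd(z,z')\geq|x(z)-x(z')|^2/(2y(z)y(z'))$.

For (iii), take a descent of length $m$ from a point $a$ to $b$. Then $\dd(a,z)\geq m+h(b)-h(z)$, so $(a|z)_b\leq E/2$. For $\zeta\in O_r(z)$ we have $(z|\zeta)_b\geq m-r-\delta>E+\delta$. So $(a|\zeta)_b\leq E/2+\delta$.
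\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{alldim}]
An {\em $L$-pattern} will consist of a finite-index subgroup $\Gamma<\Gamma_*$ and two disjoint $\Gamma$-invariant families $\cH_1,\cH_2$ of hyperplanes of $\HH^d$ such that:
\begin{itemize}
\item $\Gamma$ contains the reflection in each member of $\cH_1\cup\cH_2$;
\item two distinct members of $\cH_1\cup\cH_2$ are at distance $\geq L$, unless they lie in different families and meet orthogonally;
\item the family $\cD$ of intersections of orthogonal pairs is nonempty, and $\Gamma\backslash|\cD|$ has volume at most $v_0$.
\end{itemize}
The family $\cD$ is then $L$-sparse. We postpone the construction of patterns to Proposition~\ref{patterns}.

Given a pattern, let $W$ be the group generated by the reflections in $\cH_1\cup\cH_2$, and let $K$ be a chamber of $W$. Then $\Gamma=W\rtimes\Gamma_0$, where $\Gamma_0$ is the stabilizer of $K$. A facet of $K$ has {\em type} $i$ if it spans a member of $\cH_i$. As for any polyhedron with non-obtuse angles, two facets meet if and only if their hyperplanes do~\cite{Vinberg}.

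Let $W^k$ be the Coxeter group generated by the facets of $K$ in which the product of two distinct facets has order $2k$ if they meet, and infinite order otherwise. Let $X=(W^k\times K)/{\sim}$ be the space obtained by gluing copies of $K$ along facets in the usual way. It is simply connected~\cite[Thm.~9.1.3]{Davis}. The natural map $W^k\to W$ induces a branched cover $\pi:X\to\HH^d$ with cone angles $2\pi k$ over $\cD$. The group
\[
G=W^k\rtimes\Gamma_0
\]
acts faithfully, properly and cocompactly on $X$. The following is the heart of the matter.

\begin{proposition}\label{lower}
There is $L_0=L_0(\Gamma_*,v_0,k)$ such that $\Cdim\partial_\infty X>n$ whenever $\cD$ is $L$-sparse with $L\geq L_0$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{lower}]
We first fix some constants depending only on $d$ and $k$. Choose $\varepsilon\in(0,\frac1{10})$ so that the segment between two independent random points of $B_1\subset\RR^n$ meets any given ball of radius $2\varepsilon$ with probability at most $\frac1{100}$. Choose $r_*$ so that the hyperbolic ball of radius $r_*$ about $(0,1)$ contains $B_4\times[\varepsilon,2]$. Let $X'$ be the set of $z\in X$ with $\dd(\pi(z),|\cD|)\geq r_*$.

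For large $L$, there is $C_1$ such that any two points of $X'\cap B(z,r_*+3)$, for any $z\in X$, are joined in $X'\cap B(z,C_1)$ by a path of length at most $C_1$; one goes around the tube about the branch locus. Put $r_0=2C_1+3+2\delta$. Put $\sigma=1/(2M)$, where $M$ is the constant of Lemma~\ref{shadows}(ii) for $E=n$ and $r=r_0$. Fix $R\geq2/\sigma\geq4$ to which Lemma~\ref{flows} applies. A last constant $r_1\geq r_0+\delta$ will be fixed in Step~2.

Next let $\kappa>0$ be small, put $m=\log(1/\kappa)$, and let $L$ be large in terms of $\kappa$. In Steps 1--5, the constants $C$, the implied constants, and the rates at which the terms $o(1)$ tend to $0$ with $\kappa$, depend only on $\Gamma_*$, $v_0$ and $k$.

Suppose that $\Cdim\partial_\infty X\leq n$. Then $\partial_\infty X$ carries a $p$-regular metric $\varrho$, quasisymmetric to the visual metric, with $p\geq n$ as close to $n$ as we please. Let $\mu$ be the associated measure. Step~1 produces a number $\tau\in(0,\kappa^2]$ depending on $\cD$ and $\kappa$ but not on $\varrho$, and we require that
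\begin{equation}\label{pclose}
(k\tau^{-n})^{\frac1n-\frac1p}\leq1+\kappa .
\end{equation}
Put $w(z)=\mu(O_{r_0}(z))^{1/p}$. For a Lipschitz function $u$ on $X$, let $\|u\|\in[0,\infty]$ be the least constant such that the pointwise Lipschitz constant of $u$ is everywhere at most $\|u\|\,w$.

Let $Q\subset\RR^n$ be a cube of side $\ell$ such that $2Q\times[\kappa^2\ell,\ell]$ misses $|\cD|$. A {\em tile} is a lift $T\subset X$ of $Q\times\{\kappa\ell\}$, for such a cube. Note that $\pi(T)$ is at distance $\geq m$ from $|\cD|$. Let $\nabla_Tu\in\RR^n$ be the mean over $Q$ of the Euclidean gradient of $u|_T$, and put
\[
O(T)=\bigcup_{z\in T}O_{r_1}(z),\qquad[u]=\sup_T\frac{\ell\,|\nabla_Tu|}{\mu(O(T))^{1/p}} .
\]
Clearly $[u]\leq\|u\|/\kappa$. We will prove the following for every $u$ with $\|u\|<\infty$.
\begin{enumerate}
\item[(A)] $[u]\leq o(1)\,\|u\|$.
\item[(B)] There is a Lipschitz function $u'$ with $\|u'\|\leq C([u]+\kappa\|u\|)$, such that $u'(z)$ lies between the extreme values of $u$ on $B(z,3m)$ for every $z$.
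\end{enumerate}

\step{Step 1: a hypersurface below a tile.}
Fix a tile $T$ and rescale so that $\ell=1$. Let $\cD_T$ be the set of members of $\cD$ meeting $Q\times(0,1]$. By \eqref{rise}, they have radii $r_D<\kappa^2$. When $r_D<\infty$, put $r_D'=r_D\sqrt{1-\kappa^4}$, and let $P_D\subset U_D\subset\RR^n$ be the closed balls about $c_D$ of radii $Rr_D'$ and $(R+\kappa)r_D$. Since $L$ is large,
\begin{equation}\label{separated}
D\neq D',\quad U_D\cap U_{D'}\neq\emptyset,\quad r_D\leq r_{D'}\quad\Longrightarrow\quad r_D\leq\kappa^3r_{D'} .
\end{equation}

Pairs of fixed points of loxodromic elements of $\Gamma$ are dense, so every open half-space of $\HH^d$ contains a member of $\cD$ together with its ideal boundary. By cocompactness, this member can be found at bounded distance from any prescribed point of the bounding hyperplane. Hence there is $c'>0$, depending on $\cD$, such that every ball of radius $t$ in $\RR^n$ contains some $U_D$ with $r_D\geq c't$. Applying this at finitely many successive scales, we find $\tau\in(0,\kappa^2]$, independent of $T$, such that the balls $U_D\subset Q$ with $\kappa^2r_D\geq\tau$ cover all of $Q$ but a set of measure $\kappa$.

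Call $D\in\cD_T$ {\em selected} if
\begin{itemize}
\item $\kappa^2r_D\geq\tau$;
\item $U_D$ lies in $Q$, at distance $\geq\kappa/\sigma$ from $\partial Q$;
\item $U_D$ is disjoint from $U_{D'}$ for every other $D'\in\cD_T$ with $r_{D'}\geq r_D$.
\end{itemize}
The selected members form a finite set $\mathcal S$, and their balls $U_D$ are pairwise disjoint. If $D\in\cD_T$ satisfies the first condition, then repeated use of \eqref{separated} places $U_D$ in the $(1+O(\kappa^3))$-fold dilate of some $U_{D'}$, where $D'$ satisfies the first and third conditions. If $D'$ fails the second, then $U_{D'}$ lies within $O(\kappa)$ of $\partial Q$. It follows that
\begin{equation}\label{cover}
\sum_{D\in\mathcal S}|P_D|=1-O(\kappa).
\end{equation}

Let $s:Q\to[\tau,\kappa]$ be the supremum of the constant $\tau$ and of the functions
\[
\kappa-\sigma\,\dd(x,\partial Q),\qquad\kappa^2r_D-\sigma\,\dd(x,P_D)\ \ (D\in\mathcal S),\qquad2r_D-\sigma|x-c_D|\ \ (D\in\cD_T-\mathcal S),
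\]
where the distances are Euclidean. The function $s$ is $\sigma$-Lipschitz and equals $\kappa$ on $\partial Q$. The function attached to $D$ is positive only on $U_D$. So by \eqref{separated}, we have $s=\kappa^2r_D$ on $P_D$ for each $D\in\mathcal S$. Above $Q$, every member of $\cD_T-\mathcal S$ lies strictly under the graph of $s$. Every $D\in\mathcal S$ lies above the interior of $P_D$.

Descending from $T$ therefore lifts the graph of $s$ over $Q-\bigcup_{\mathcal S}\mathrm{int}\,P_D$ to a set $\Sigma_0\subset X$. For $D\in\mathcal S$, the ball $P_D\times\{\kappa^2r_D\}$ meets $|\cD|$ in a single round sphere, of radius $r'_D$. Let $\widehat P_D$ be the component of its preimage that meets $\Sigma_0$. Up to a similarity of ratio $r_D'$ taking $\nu$ to $\nu_D$, this is a copy of $Y_R$, attached to $\Sigma_0$ along $\partial_0Y_R$. Put $\Sigma=\Sigma_0\cup\bigcup_{\mathcal S}\widehat P_D$. Gradients and integrals on $\Sigma$ refer to the Euclidean coordinate $x$.

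For $D\in\mathcal S$, take a grid of cubes of side $\kappa r_D$ separated by gaps of width $\kappa^{3/2}r_D$. Keep the cubes that lie in $P_D$ at distance $\geq\sqrt\kappa\,r_D$ from the sphere $\partial_\infty D$. For each such cube $Q'$, the box $2Q'\times[\kappa^3r_D,\kappa r_D]$ misses $D$. It misses the other members of $\cD$ as well, being within $3m+C$ of $D$. So the $k$ lifts of $Q'$ to $\widehat P_D$ are tiles, which we call {\em children} of $T$. There are at most $k\tau^{-n}$ children $T_i$, and they cover all but a proportion $o(1)$ of each $\widehat P_D$.

\step{Step 2: shadows of $\Sigma$.}
We show that
\begin{equation}\label{packing}
\sum_i\mu(O(T_i))\leq\mu(O(T))\qquad\text{and}\qquad\int_\Sigma w^p s^{-n}\leq C\mu(O(T)).
\end{equation}
Let $b$ be the point at height $1$ above the center of $T$. For $z\in\Sigma$, let $z_T$ be the point of $T$ with $x(z_T)=x(z)$.

If $z\in\Sigma_0$, the vertical segment from $z$ up to height $1$ misses the branch locus. Its top point $a$ overlooks $z$ with error $0$, and $b$ overlooks $z$ with error $n$. Since $z_T$ lies on the geodesic from $a$ to $z$, we have $(a|\zeta)_{z_T}\leq(a|\zeta)_z$ for all $\zeta$. Lemma~\ref{shadows}(i) then gives $O_{r_0}(z)\subset O_{r_0+\delta}(z_T)\subset O(T)$.

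Now let $z\in\widehat P_D$. The box $P_D\times[\kappa^2r_D,3r_D]$ meets $|\cD|$ only in a spherical cap of $D$. So the component of its preimage containing $\widehat P_D$ is its $k$-fold cyclic cover branched over this cap. The part of this component above height $r_D/2$ has diameter bounded in terms of $R$, and it is reached by a descent from $z_T$. Every descent of length $m$ ending at $z$ extends upward into this part. Hence both $b$ and $z_T$ overlook $z$ with an error $E_1$ depending only on $d$ and $R$. We set $r_1=\max\{r_0,E_1\}+\delta$. By Lemma~\ref{shadows}(iii), $O_{r_1}(z)\subset O_{r_1}(z_T)\subset O(T)$.

Suppose that $O_{r_1}(z)$ meets $O_{r_1}(z')$, where $z\in\widehat P_D$, $z'\in\widehat P_{D'}$ and $r_{D'}\leq r_D$. By Lemma~\ref{shadows}(ii), $|x(z)-x(z')|\leq C\kappa^2r_D$. So $x(z')\in U_D$, whence $D'=D$ and $\dd(z,z')\leq C$. If $z$ and $z'$ lie in children, these children lie over the same cube, because of the gaps. They then coincide, because tiles are at distance $\geq m$ from the branch locus. Thus the sets $O(T_i)$ are disjoint subsets of $O(T)$, which proves the first inequality in \eqref{packing}.

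For the second, by Fubini it suffices to bound, for each $\zeta$, the integral of $s^{-n}$ over $\{z\in\Sigma:\zeta\in O_{r_0}(z)\}$. By the previous paragraph, the sets $\widehat P_D$ contribute at most $C$ in total. If $z,z'\in\Sigma_0$ both lie in this set and $y(z')\leq y(z)$, then $|x(z)-x(z')|\leq y(z)/(2\sigma)$ by the choice of $\sigma$. As $s$ is $\sigma$-Lipschitz, $y(z')\geq y(z)/2$. So $\Sigma_0$ also contributes at most $C$.

\step{Step 3: the orientations average out.}
We show that, for every unit vector $\xi$,
\begin{equation}\label{cancel}
\sum_{D\in\mathcal S}r_D^n\big((\xi\cdot\nu_D)^2-\tfrac1n\big)=o(1).
\end{equation}
Apply Lemma~\ref{tensor} with $A=\xi\otimes\xi-\frac1nI$ and $\Omega=\{(x,y):x\in Q,\ s(x)\leq y\leq\kappa\}$. If $D\in\mathcal S$, the support of $S_D$ lies in $P_D\times(0,3r_D]$, so it leaves $\Omega$ only at heights below $\kappa^2r_D$. If $D\notin\mathcal S$, then $D$ misses $\Omega$, so the support of $S_D$ meets $\Omega$ only within $N_1(\partial\Omega)$. By (a) and (b), the sum in \eqref{cancel} is thus at most $C\kappa^4+C\int_{N_1(\partial\Omega)}\cE y^n$ in absolute value.

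The set $\partial\Omega$ consists of the graphs over $Q$ of the $1$-Lipschitz functions $f=s$ and $f=\kappa$. By Fubini and (c),
\[
\int_{N_1(\partial\Omega)}\cE y^n\leq C\sum_{f}\int_Q\Big(\int_{B((x,f(x)),2)}\cE\Big)dx\leq C\sum_f\int_Q\frac{dx}{1+\dd((x,f(x)),|\cD|)} .
\]
The distance in the denominator is at least $m$ on the images of $T$ and of its children. By \eqref{cover}, the children lie over all of $Q$ but a set of measure $o(1)$. This proves \eqref{cancel}.

\step{Step 4: proof of {\rm(A)}.}
Write $\nabla_Tu=|\nabla_Tu|\,\xi$ with $|\xi|=1$, and let $v=u|_\Sigma$. Define a vector field $\theta$ on $\Sigma$ as follows. On $\Sigma_0$ it equals $\xi$. On $\widehat P_D\cong Y_R$ it is the field of Lemma~\ref{flows} for the direction $\xi$, transported without change of length. Since $\Sigma$ and $T$ agree over $\partial Q$, the divergence theorem and Lemma~\ref{flows} give
\[
|\nabla_Tu|=\int_{\partial Q}v\;\xi\cdot\mathbf n=\int_\Sigma\theta\cdot\nabla v .
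\]
By Lemma~\ref{flows}, \eqref{cover} and \eqref{cancel},
\[
\int_\Sigma|\theta|^q\leq1+\sum_{D\in\mathcal S}(r'_D)^n\Big(-c+\beta\big((\xi\cdot\nu_D)^2-\tfrac1n\big)\Big)=1-\frac c{|B_R|}+o(1).
\]
So $(1+\kappa)\|\theta\|_q\leq\lambda$ for small $\kappa$, where $\lambda<1$ depends only on $d$ and $k$.

Let $\theta'$ equal the mean $\theta_i$ of $\theta$ on each child $T_i$, and vanish elsewhere. Then $\|\theta'\|_q\leq\|\theta\|_q$. The fields of Lemma~\ref{flows} form a compact subset of $L^q(Y_R)$, and $\Sigma_0$ has measure $O(\kappa)$. Hence $\|\theta-\theta'\|_q=o(1)$.

Let $\ell_i$ be the side of the cube under $T_i$. Using $(n-1)q=n$, H\"older's inequality, \eqref{pclose} and \eqref{packing}, we get
\begin{align*}
\Big|\int_\Sigma\theta'\cdot\nabla v\Big|&\leq[u]\sum_i|\theta_i|\,\ell_i^{n-1}\mu(O(T_i))^{1/p}\\
&\leq[u]\,\|\theta'\|_q\Big(\sum_i\mu(O(T_i))^{n/p}\Big)^{1/n}\leq\lambda\,[u]\,\mu(O(T))^{1/p}.
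\end{align*}
On the other hand, $|\nabla v|\leq2\|u\|w/s$ almost everywhere, and $\int_\Sigma s^{-n}\leq k\tau^{-n}$. The same three facts give
\[
\|\nabla v\|_n\leq2\|u\|\Big(\int_\Sigma w^ps^{-n}\Big)^{1/p}(k\tau^{-n})^{\frac1n-\frac1p}\leq C\|u\|\,\mu(O(T))^{1/p}.
\]
Altogether $|\nabla_Tu|\leq(\lambda[u]+o(1)\|u\|)\,\mu(O(T))^{1/p}$. Taking the supremum over $T$ yields (A), since $[u]$ is finite.

\step{Step 5: proof of {\rm(B)}.}
Let $z_1\in X'$, with $\pi(z_1)=(x_1,y_1)$. Lift the horizontal ball of Euclidean radius $y_1$ about $\pi(z_1)$ through $z_1$. From almost every point of this lift there is a unique descent to height $\kappa^2y_1$. Evaluating $u$ at the endpoints gives a function on the ball, and we let $u^\sharp(z_1)$ be a median of this function.

Fix $z\in X$ and put $\Delta=([u]+\kappa\|u\|)\,w(z)$. We claim that there is $\varepsilon'=\varepsilon'(d)>0$ such that
\begin{equation}\label{median}
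|u^\sharp(z_1)-u^\sharp(z_2)|\leq C\Delta\quad\text{if }z_1,z_2\in X',\ \ \dd(z,z_1)\leq C_1,\ \ \dd(z_1,z_2)\leq\varepsilon' .
\end{equation}
Normalize so that $\pi(z_1)=(0,1)$. At most one member of $\cD$ meets $B_3\times[\kappa^3,2]$, and by \eqref{rise} its radius is less than $\varepsilon$. Let $Z\subset\RR^n$ be the concentric ball of radius $2\varepsilon$, or the empty set if there is no such member. Put $V=B_2-Z$, and let $V^+$ be the $n\kappa$-neighborhood of $V$.

Lift $B_3\times\{1\}$ through $z_1$. For $x\in V^+$ and $t\in[\kappa^2/2,2\kappa^2]$, let $z_{x,t}$ be the point at height $t$ on the descent from the point of this lift over $x$. For $x\in V$, the points $z_{x',\kappa^2}$, with $x'$ in the cube of side $\kappa$ centered at $x$, form a tile $T_x$.

The point $z$ overlooks each $z_{x,t}$ with error $2C_1+3$. By Lemma~\ref{shadows}(iii), $O_{r_1}(z_{x,t})\subset O_{r_0}(z)$. By Lemma~\ref{shadows}(ii) and Fubini, it follows that
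\[
\int_{V^+}\mu(O_{r_1}(z_{x,t}))\,dx\leq C\kappa^{2n}w(z)^p,\qquad\int_V\mu(O(T_x))\,dx\leq C\kappa^nw(z)^p .
\]
Let $v(x)=u(z_{x,\kappa^2})$, and let $\bar v(x)$ be the mean of $u$ over $T_x$, so that $\nabla\bar v(x)=\nabla_{T_x}u$. By \eqref{pclose} we have $\kappa^{2n/p-2}\leq2$. H\"older's inequality now gives
\begin{gather*}
\int_V|\nabla\bar v|\leq C[u]\,w(z),\qquad\int_V|v-\bar v|\leq C\kappa\int_{V^+}|\nabla v|\leq C\kappa\|u\|\,w(z),\\
\int_V|u(z_{x,t})-v(x)|\,dx\leq C\kappa^{2n/p}\|u\|\,w(z)\leq C\kappa\|u\|\,w(z).
\end{gather*}

Integrate $\nabla\bar v$ along segments, as in the usual proof of the Poincar\'e inequality. This shows that the integral of $|\bar v(x)-\bar v(x')|$, over the pairs $x,x'\in B_1$ whose segment misses $Z$, is at most $C\Delta$. By the choice of $\varepsilon$ and Markov's inequality, there is a number $\gamma$ such that $|\bar v-\gamma|\leq C\Delta$ on $95\%$ of $B_1$. By the remaining two estimates, for each $t$ we have $|u(z_{x,t})-\gamma|\leq C\Delta$ on $90\%$ of $B_1$. If $\varepsilon'$ is small, the function defining $u^\sharp(z_j)$, for $j=1,2$, is therefore within $C\Delta$ of $\gamma$ on more than half of its domain. This proves \eqref{median}.

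Take a maximal $1$-separated subset $\mathcal N$ of $X'$. The balls of radius $r_*+1$ about its points cover $X$. Choose a partition of unity $(\varphi_a)_{a\in\mathcal N}$ subordinate to the balls $B(a,r_*+2)$, with multiplicity and Lipschitz constants at most $C$. Put $u'=\sum_a u^\sharp(a)\varphi_a$. By \eqref{median} and the choice of $C_1$, the values $u^\sharp(a)$ with $\dd(a,z)\leq r_*+3$ differ by at most $C\Delta$. So the pointwise Lipschitz constant of $u'$ at $z$ is at most $C\Delta$. Only values of $u$ within $2m+C\leq3m$ of $z$ enter into $u'(z)$. This proves (B).

\step{Step 6: conclusion.}
Fix $\kappa$ so small that (A) and (B) give $\|u'\|\leq\frac12\|u\|$. This determines $L_0$. From here on, constants may depend on all the data.

We construct a function with $\|u\|<\infty$. Fix $o\in X$, and use the visual metric $\exp(-(\cdot|\cdot)_o)$. For $z\in X$, let $\zeta_z$ be the endpoint of a ray from $o$ through $z$, and put $t=\exp(-\dd(o,z))$. Take a descent of length $m$ from a point $a$ to $z$. Lifting three rays from $\pi(z)$ at mutual angles $2\pi/3$, we get three points of $\partial_\infty X$ whose pairwise Gromov products at $z$ are at most $1$. By hyperbolicity, one of them, say $\zeta$, has both $(a|\zeta)_z$ and $(o|\zeta)_z$ at most $1+\delta$. Every $\zeta'$ with $(\zeta|\zeta')_z>1+2\delta$ lies in $O_{r_0}(z)$.

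Thus $O_{r_0}(z)$ contains a visual ball of radius $t/C$ whose center is within $Ct$ of $\zeta_z$. If $\dd(z,z')\leq3$, then $\zeta_{z'}$ is also within $Ct$ of $\zeta_z$. Since $\partial_\infty X$ is connected, quasisymmetry and $p$-regularity give $\varrho(\zeta_z,\zeta_{z'})\leq Cw(z)$.

Let $f$ be a $\varrho$-Lipschitz function on $\partial_\infty X$, equal to $0$ near some point $\zeta_0$ and to $1$ near another point $\zeta_1$. Interpolate the values $f(\zeta_z)$, for $z$ in a maximal $1$-separated subset of $X$, by a Lipschitz partition of unity subordinate to balls of radius $2$. We obtain a function $u_0$ with $\|u_0\|<\infty$, equal to $0$ on a horoball centered at $\zeta_0$ and to $1$ on a horoball centered at $\zeta_1$.

Put $u_{j+1}=u_j'$. By (B), the function $u_j$ takes the values $0$ and $1$ at two points of the line from $\zeta_0$ to $\zeta_1$ that are at most $6mj+C$ apart. Hence
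\[
1\leq(6mj+C)\,2^{-j}\,\|u_0\|\,\mu(\partial_\infty X)^{1/p}
\]
for all $j$, which is absurd.
\end{proof}

We next realize $G$ as a Kleinian group. The idea of folding the branched cover into $\HH^{d+1}$ goes back to~\cite[\S3.7]{GT}, and the tilted walls below are those of~\cite{Douba}. Our count of orbit points is crude; see~\cite{CIM} for a finer study of the entropy of $X$.

\begin{proposition}\label{realization}
For $L$ large, the group $G$ associated to an $L$-pattern has a faithful convex cocompact representation $\rho:G\to\Isom(\HH^{d+1})$ whose limit set $\Lambda$ satisfies $\dim_H\Lambda\leq n+C/L$, where $C=C(d,k)$. On $\Gamma_0$, the representation $\rho$ is the standard inclusion.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{realization}]
Use the hyperboloid models in $\RR^{d,1}\subset\RR^{d,1}\oplus\RR e_0$, where $e_0$ is a unit spacelike vector, and let $\Gamma_0$ fix $e_0$. Choose $\alpha\in(0,\frac\pi2)$ with $\sin^2\alpha=\cos\frac\pi{2k}$. For a facet $F$ of $K$ of type $i$, with outward unit normal $u_F$, put
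\[
u_F'=(\cos\alpha)\,u_F+(-1)^i(\sin\alpha)\,e_0 .
\]
If distinct facets $F$ and $F'$ meet, then $\langle u'_F,u'_{F'}\rangle=-\cos\frac\pi{2k}$. Sending each $F$ to the reflection in $u_F'$ therefore defines a representation $\rho$ of $G$. This reflection fixes $F$ pointwise, so the inclusion of $K$ extends to a $1$-Lipschitz equivariant map $\iota:X\to\HH^{d+1}$.

Consider first the model $\iota_\infty:X_\infty\to\HH^{d+1}$ obtained when $K$ is replaced by a quadrant with outward normals $u_1,u_2$, of types $1$ and $2$. The directions normal to the edge of the quadrant and pointing into it form an arc of unit vectors $-a_1u_1-a_2u_2$, with $a_i\geq0$. Such a vector has inner product $-a_i\cos\alpha$ with $u_i'$. So in the normal $2$-sphere of the edge in $\HH^{d+1}$, the arc crosses a fundamental lune of the dihedral group from side to side, avoiding the poles. Its $4k$ images thus form an embedded polygon, which is a bilipschitz image of the normal circle in $X_\infty$.

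In both $X_\infty$ and $\HH^{d+1}$, consider two points at distances $r,r'$ from the edge whose projections to the edge are $l$ apart. Let $\vartheta$ be their angular distance, truncated at $\pi$. The hyperbolic cosine of their distance is
\[
(\cosh r\cosh r'\cosh l-\sinh r\sinh r')+(1-\cos\vartheta)\sinh r\sinh r' .
\]
Both terms are nonnegative, and $\iota_\infty$ changes only $1-\cos\vartheta$, by a bounded factor. Hence $\iota_\infty$ decreases distances by at most an additive constant $C$.

A ball of radius less than $L/2$ about a point of $K$ meets at most one facet of each type, and if it meets two, they are orthogonal. So on any ball of $X$ of radius less than $L/2$, the map $\iota$ agrees up to isometries with the model. Put $t=L/5$, and let $z_j$ be the images under $\iota$ of points spaced $t$ apart along a geodesic of $X$. Then $\dd(z_j,z_{j+1})\geq t-C$ and $(z_{j-1}|z_{j+1})_{z_j}\leq C$. By hyperbolicity and induction, $(z_0|z_{j+1})_{z_j}\leq C+\delta$, and so $\dd(z_0,z_j)\geq j(t-3C-2\delta)$. After enlarging $C$, we obtain
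\begin{equation}\label{qi}
\dd(\iota(z),\iota(z'))\geq(1-C/L)\,\dd(z,z')-L\qquad(z,z'\in X).
\end{equation}
Thus $\rho$ has finite kernel and convex cocompact image. The kernel fixes a point of $X$ and acts trivially on $\partial_\infty X$. It therefore fixes every ray from that point, and is trivial.

A ball of radius $t+3$ in $X$ has at most $k$ times the volume of a hyperbolic ball of that radius. So a maximal $1$-separated subset of $X$ has at most $C\exp(nt)$ points in each ball of radius $t+2$. By induction, it has at most $(C\exp(nt))^j$ points in each ball of radius $jt$. The critical exponent of $G$ on $X$ is thus at most $n+C/L$. By \eqref{qi}, a bound of the same form holds for $\rho(G)$, and hence for $\dim_H\Lambda$.
\end{proof}

It remains to supply patterns for which $v_0$ does not depend on $L$. The polyhedron in the first part is built as in~\cite{Douba}.

\begin{proposition}\label{patterns}
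For every $d\geq4$, there are $\Gamma_*$ and $v_0$ for which $L$-patterns exist for all $L$. For $d=4$, one can take $\Gamma$ to be the reflection group of a compact right-angled polyhedron $P$, and $\cH_i=\Gamma H_i$ for two adjacent walls $H_1,H_2$ of $P$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{patterns}]
Let $d=4$, and let $\Gamma_*$ be the reflection group of a right-angled $120$-cell $P_*$. Every compact subset of $\HH^4$ lies in a compact convex union of translates of $P_*$, and such a union is a right-angled polyhedron~\cite[\S3.1]{ALR}. The same holds for the induced tiling of a wall by dodecahedra. We also use that the orthogonal projection of a right-angled polyhedron to one of its walls is the corresponding facet.

Let $H_1,H_2$ be walls of $P_*$ meeting along a pentagonal face $V$. Let $K_0\supset P_*$ be the polyhedron bounded by $H_1$, $H_2$ and the five further walls of $P_*$ through the sides of $V$. These five walls are orthogonal to both $H_1$ and $H_2$. For $i=1,2$, choose a compact convex union of dodecahedra in $H_i$ containing $P_*\cap H_i$ and the $L$-neighborhood of $V$ in $H_i$. Let $K_i$ be its preimage under the orthogonal projection to $H_i$. Let $K_3$ be a compact convex union of $120$-cells containing $P_*$ and the $L$-neighborhoods of $K_1\cap H_1$ and $K_2\cap H_2$. Then
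\[
P=K_0\cap K_1\cap K_2\cap K_3
\]
is a compact right-angled polyhedron, with $P\cap H_1\cap H_2=V$. Its reflection group $\Gamma$ has finite index in $\Gamma_*$.

Let $F$ be a facet of $P$ whose wall is neither equal nor orthogonal to $H_1$. Then $F$ lies in $\partial K_2$ or in $\partial K_3$, and in both cases $\dd(F,P\cap H_1)\geq L$. In the first case, this is because the projection to $H_2$ sends $P\cap H_1$ into $V$ and sends $F$ to distance $\geq L$ from $V$. Consequently $\dd(F,H_1)\geq L$.

Let $W_1$ be generated by the reflections in $H_1$ and in the walls of $P$ orthogonal to $H_1$. This group preserves $H_1$, and the boundary of $W_1P$ consists of translates of facets $F$ as above. So $W_1P$ contains the $L$-neighborhood of $H_1$. A wall of $\Gamma$ at distance less than $L$ from $H_1$ is therefore a wall of $W_1$, and so is equal or orthogonal to $H_1$. The same holds for $H_2$.

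Distinct walls of $P$ lie in distinct $\Gamma$-orbits, and two crossing walls of $\Gamma$ are simultaneous translates of two adjacent walls of $P$. Hence the families $\cH_i=\Gamma H_i$ form an $L$-pattern, with $\Gamma\backslash|\cD|=V$.

For general $d$, let $\mathcal O=\mathbb Z[\sqrt2]$, and let $\Gamma_*$ be the group of $\mathcal O$-linear isometries of the form $x_1^2+\dots+x_d^2-\sqrt2\,x_{d+1}^2$ that preserve $\HH^d$. The Galois conjugate form is positive definite, and $\Gamma_*$ is a cocompact lattice. Let $e_1,e_2$ be the first two basis vectors. For a prime $\mathfrak p$ of $\mathcal O$ of large norm, put
\[
E_i=\{u\in\mathcal O^{d+1}:\langle u,u\rangle=1,\ u\equiv\pm e_i\bmod\mathfrak p\},\qquad\cH_i=\{u^\perp:u\in E_i\}.
\]
Let $\Gamma$ consist of the $\gamma\in\Gamma_*$ with $\gamma e_i\equiv\pm e_i\bmod\mathfrak p$ for $i=1,2$. It preserves each $\cH_i$ and contains the reflections in their members.

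Let $u\in E_i$ and $u'\in E_j$. After a change of sign, $\langle u,u'\rangle-\delta_{ij}$ lies in $\mathfrak p$, and its Galois conjugate has absolute value at most $2$. So this number is either zero or at least half the norm of $\mathfrak p$ in absolute value. If it is zero and $i=j$, then $u=u'$, by definiteness of the conjugate form. The second condition for a pattern therefore holds once $\mathfrak p$ is large.

Finally we bound the volume. There are finitely many $\Gamma_*$-orbits of orthonormal pairs in $\mathcal O^{d+1}$. Indeed, by cocompactness each orbit contains a pair that is bounded in both real embeddings. Let $(u_1,u_2)$ represent one of these orbits. The pair splits off an orthogonal complement $\mathcal L\subset\mathcal O^{d+1}$, of rank $d-1\geq3$ and signature $(d-2,1)$. Its stabilizer in $\Gamma_*$ acts cocompactly on $u_1^\perp\cap u_2^\perp$.

By strong approximation for the spin group~\cite[Thm.~7.12]{PR}, the image of this stabilizer in $\mathrm O(\mathcal L/\mathfrak p\mathcal L)$ has index at most $4$ for all but finitely many $\mathfrak p$. As $\Gamma$ contains the principal congruence subgroup of level $\mathfrak p$, the pairs of $\Gamma_*(u_1,u_2)$ lying in $E_1\times E_2$ fall into at most $16$ orbits under $\Gamma$. The stabilizer in $\Gamma_*$ of each such pair lies in $\Gamma$. So the volume of $\Gamma\backslash|\cD|$ is bounded independently of $\mathfrak p$.
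\end{proof}

We can now finish. Take $L$-patterns as in Proposition~\ref{patterns}, with $L\to\infty$. By Proposition~\ref{realization}, each limit set $\Lambda$ is quasisymmetric to $\partial_\infty X\cong S^{d-1}$. Together with Proposition~\ref{lower}, this gives
\[
d-1<\Cdim\Lambda\leq\dim_H\Lambda\leq d-1+C/L .
\]
Pass to a subsequence along which $\dim_H\Lambda_{j+1}<\Cdim\Lambda_j$. The conformal dimensions then decrease strictly, so the groups are pairwise non-quasiisometric. By Selberg's lemma, $G$ has a torsion-free subgroup of finite index, and this subgroup acts freely and cocompactly on the Gromov--Thurston smoothing of $X$. Passing to these subgroups, and to a further subsequence, proves Theorem~\ref{alldim}.

For Theorem~\ref{main}, use the patterns given by the right-angled polyhedra $P$. The reflections in the walls of $P$ other than $H_1,H_2$ preserve $K\supset P$, and together with $W$ they generate $\Gamma$. So they generate $\Gamma_0$, and $K=\Gamma_0P$. In particular, $\Gamma_0$ is transitive on the facets of $K$ of each type. The quotient of $G$ by the normal closure $G'$ of $\Gamma_0$ is therefore dihedral of order $4k$. Thus $\rho(G')$ is a reflection group of finite index in $\rho(G)$.

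A finite-order element of $G'$ is conjugate in $G$ to one fixing a point of $K$. The stabilizer of that point in $W^k$ injects into the dihedral quotient, so the latter element lies in $\Gamma_0$. It then has order at most $2$, as $\Gamma_0$ is a right-angled Coxeter group. A dihedral angle $\pi/l$ of $\rho(G')$ would give an element of order $l$. Hence $\rho(G')$ is right angled, and Theorem~\ref{main} follows.
\end{proof}

\begin{remark}
The degree $k$ was arbitrary, so infinitely many quasiisometry classes already occur with $k=2$. For $d=4$, the group $G$ is the Coxeter group of $P$ with the label of a single pentagonal face changed from $2$ to $2k$, as in~\cite{Douba}. The proof there that $G$ is not virtually a lattice relies on Mostow rigidity and applies to every $P$. Ours relies on Liouville's theorem, which is where the hypothesis $d\geq4$ enters Lemma~\ref{flows}, and it requires $L$ to be large.
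\end{remark}

\begin{remark}
Proposition~\ref{lower} gives no explicit lower bound for $\Cdim\partial_\infty X-n$, so we do not determine which pairs of our groups are quasiisometric. The bound on the volume of the branch locus is used only in Lemma~\ref{tensor}. We do not know whether the proposition holds without this bound, or for small $L$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ALR} I.~Agol, D.~D. Long and A.~W. Reid, {\em The Bianchi groups are separable on geometrically finite subgroups}, Ann. of Math. 153 (2001).

\bibitem{BK} M.~Bonk and B.~Kleiner, {\em Rigidity for quasi-M\"obius group actions}, J. Differential Geom. 61 (2002).

\bibitem{BP} M.~Bourdon and H.~Pajot, {\em Cohomologie $\ell_p$ et espaces de Besov}, J. Reine Angew. Math. 558 (2003).

\bibitem{CDSS} C.~H. Cashen, P.~Dani, K.~Schreve and E.~Stark, {\em Conformal dimension bounds, Pontryagin sphere boundaries, and algebraic fibering of right-angled Coxeter groups}, Int. Math. Res. Not. (2026), rnag144.

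\bibitem{CIM} N.~Cavallucci and M.~Incerti-Medici, {\em The entropy of Gromov--Thurston manifolds and branched coverings}, arXiv:2608.24220.

\bibitem{Davis} M.~W. Davis, {\em The geometry and topology of Coxeter groups}, Princeton Univ. Press, 2008.

\bibitem{Douba} S.~Douba, {\em Convex cocompact right-angled Gromov--Thurston polyhedra}, arXiv:2608.19640.

\bibitem{FP} J.~Fine and B.~Premoselli, {\em Examples of compact Einstein four-manifolds with negative curvature}, J. Amer. Math. Soc. 33 (2020).

\bibitem{Gromov} M.~Gromov, {\em Hyperbolic groups}, in Essays in group theory, Springer, 1987.

\bibitem{GT} M.~Gromov and W.~Thurston, {\em Pinching constants for hyperbolic manifolds}, Invent. Math. 89 (1987).

\bibitem{IM} T.~Iwaniec and G.~Martin, {\em Geometric function theory and non-linear analysis}, Oxford Univ. Press, 2001.

\bibitem{JS} T.~Januszkiewicz and J.~\'Swi\k{a}tkowski, {\em Hyperbolic Coxeter groups of large dimension}, Comment. Math. Helv. 78 (2003).

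\bibitem{Kapovich} M.~Kapovich, {\em Kleinian groups in higher dimensions}, in Geometry and dynamics of groups and spaces, Progr. Math. 265, Birkh\"auser, 2008.

\bibitem{Koiso} N.~Koiso, {\em Non-deformability of Einstein metrics}, Osaka J. Math. 15 (1978).

\bibitem{LM} G.-S. Lee and L.~Marquis, {\em Anti-de Sitter strictly GHC-regular groups which are not lattices}, Trans. Amer. Math. Soc. 372 (2019).

\bibitem{Ma} J.~Ma, {\em One boundary, infinitely geometries}, arXiv:2610.15406.

\bibitem{MT} J.~M. Mackay and J.~T. Tyson, {\em Conformal dimension: theory and application}, Amer. Math. Soc., 2010.

\bibitem{Milton} G.~W. Milton, {\em The theory of composites}, Cambridge Univ. Press, 2002.

\bibitem{Pansu} P.~Pansu, {\em Dimension conforme et sph\`ere \`a l'infini des vari\'et\'es \`a courbure n\'egative}, Ann. Acad. Sci. Fenn. Ser. A I Math. 14 (1989).

\bibitem{PR} V.~Platonov and A.~Rapinchuk, {\em Algebraic groups and number theory}, Academic Press, 1994.

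\bibitem{SV} A.~Sisto and G.~Viaggi, {\em Distinguishing Gromov--Thurston manifolds using algebraic Dehn fillings}, arXiv:2606.27074.

\bibitem{Sullivan} D.~Sullivan, {\em The density at infinity of a discrete group of hyperbolic motions}, Publ. Math. IH\'ES 50 (1979).

\bibitem{Vinberg} \`E.~B. Vinberg, {\em Hyperbolic reflection groups}, Russian Math. Surveys 40 (1985).

\bibitem{Yue} C.~Yue, {\em Dimension and rigidity of quasi-Fuchsian representations}, Ann. of Math. 143 (1996).

\end{thebibliography}

\end{document}
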